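\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm,itemsep=1mm}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\Gm{\mathbb{G}_m}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cU{\mathcal{U}}
\def\cS{\mathcal{S}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\fb{\mathfrak{b}}
\def\bA{\mathbf{A}}
\def\sE{\mathsf{E}}
\def\sT{\mathsf{T}}
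\def\un{{\underline{\nu}}}
\def\um{{\underline{\mu}}}
\def\sst{\mathrm{ss}}
\def\mov{\mathrm{mov}}
\def\gr{\mathrm{gr}}
\def\ev{\mathrm{ev}}
\def\ch{\mathrm{ch}}
\def\CH{\mathrm{CH}}
\def\DM{\mathrm{DM}}
\def\Hom{\mathrm{Hom}}
\def\BPS{\mathbf{BPS}}

\title[Motivic $\chi$-independence]{Motivic $\chi$-independence for surfaces with nef anticanonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $\chi$-independence for one-dimensional sheaves at the level of motives relative to the space of supports. The result holds for every smooth surface with nef anticanonical class, in any characteristic, and with no coprimality assumption. We construct BPS motives, prove an integrality theorem for them, and show that a Hecke operator identifies the BPS motives of consecutive Euler characteristics. For complex symplectic surfaces, passing to Hodge modules recovers the theorem of Davison, Hennecart, Kinjo, Schiffmann and Vasserot. The proof uses torus localization and needs neither vanishing cycles nor finite-dimensionality of motives.
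\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(S,H)$ be a polarized smooth projective surface over an algebraically closed field $\Bbbk$. Fix an open subset $S^\circ\subset S$ such that
\begin{equation}\label{nef}
K_S\cdot C\leqslant0\quad\text{for every complete curve }C\subset S^\circ .
\end{equation}
Thus $S^\circ$ may be a K3, abelian, Enriques, bielliptic or del Pezzo surface, any quasi-projective symplectic surface, or the total space of a line bundle of degree at least $2g-2$ on a curve of genus $g$.

Let $\nu=(\beta,\chi)$ consist of a nonzero numerical curve class and an integer. Let $\cM^\sst(\nu)$ be the stack of $H$-semistable one-dimensional sheaves of class $\beta$ and Euler characteristic $\chi$ supported in $S^\circ$, and let $M(\nu)$ be its moduli space. The Fitting support gives maps
\[
\rho\colon\cM^\sst(\nu)\to B_\beta,\qquad \pi\colon M(\nu)\to B_\beta
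\]
to the scheme of effective divisors of class $\beta$ on $S$ contained in $S^\circ$. The space $M(\nu)$ depends strongly on $\chi$, but Gopakumar--Vafa theory predicts that a suitable cohomology of it does not. We show that this independence is induced by algebraic cycles and holds modulo rational equivalence.

\subsection{$\chi$-independence in cohomology}
Over $\mathbb C$, cohomological integrality expresses the Borel--Moore homology of the stacks $\cM^\sst(\nu)$ of a given slope in terms of BPS sheaves. Toda \cite{Toda} conjectured that the invariants obtained by pushing these sheaves to the Chow variety are independent of $\chi$.

For del Pezzo surfaces the BPS sheaf is the intersection complex \cite{Me}, and the conjecture is a theorem of Maulik--Shen \cite{MS} and Yuan \cite{Yuan}. Kinjo--Koseki \cite{KK} proved it for Higgs bundles. For symplectic surfaces it is the main theorem of Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite[Thm.~1.2]{DHKSV}, found independently by Groechenig, Wyss and Ziegler \cite{GWZ}.

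The isomorphism of \cite{DHKSV} is a Hecke operator. It is constructed from vanishing cycles on $S\times\mathbb A^1$, using the symplectic form. It is shown to be invertible by taking traces on the finite-dimensional multiplicity spaces of the decomposition theorem.

\subsection{$\chi$-independence for motives}
For Higgs bundles of coprime rank and degree, $\chi$-independence was proved for absolute motives by Hoskins--Pepin Lehalleur \cite{HPL}. Maulik--Shen--Yin \cite[Thm.~0.5]{MSY} proved it relative to the Hitchin base, by deforming to a family of integral spectral curves. For smooth moduli spaces on a K3 surface, \cite{MSY2} gives isomorphisms of absolute homological motives and lifts them to Chow motives under a Franchetta hypothesis. These results all exclude strictly semistable sheaves.

\subsection{Main theorems}
We work in the category $\DM(B_\beta)$ of rational motives. Let $\omega$ denote the dualizing object, and put $X\{n\}=X(n)[2n]$ and $X[u]=\bigoplus_{n\geqslant0}X\{-n\}$. Fix a smooth connected very ample curve $D\subset S$ with $D\cdot H>\beta\cdot H$, and set $N=D\cdot\beta$.

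\begin{theorem}\label{main}
For every $\chi\in\Z$ there is a constructible direct summand $\BPS_{\beta,\chi}$ of $\rho_*\omega_{\cM^\sst(\beta,\chi)}$ with the following properties.
\begin{enumerate}
\item If all semistable sheaves of class $(\beta,\chi)$ are stable, then $\BPS_{\beta,\chi}=\pi_*\omega_{M(\beta,\chi)}\{-1\}$.
\item Up to a canonical isomorphism, $\BPS_{\beta,\chi}$ is independent of $H$.
\item Hecke modification of length one along $D$ is an isomorphism
\[
\sT\colon\BPS_{\beta,\chi}\xrightarrow{\ \sim\ }\BPS_{\beta,\chi+1}\quad\text{in }\DM(B_\beta).
\]
Moreover $(\sT/N)^N$ differs from tensoring with $\cO(D)$ by a unipotent automorphism.
\end{enumerate}
\end{theorem}

The name is justified by the following integrality theorem. Here $\boxtimes_\oplus$ is the external product followed by pushforward along the sum of divisors.

\begin{theorem}\label{integrality}
Hall multiplication induces an isomorphism in $\DM(B_\beta)$
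\[
\bigoplus_{k\geqslant1}\Big(\bigoplus_{\nu_1+\dots+\nu_k=\nu}
\BPS_{\nu_1}[u]\boxtimes_\oplus\dots\boxtimes_\oplus\BPS_{\nu_k}[u]\,
\big\{\textstyle\sum_{i<j}\beta_i\cdot\beta_j\big\}\Big)^{\mathfrak S_k}
\cong\rho_*\omega_{\cM^\sst(\nu)}.
\]
The classes $\nu_i=(\beta_i,\chi_i)$ have the same slope as $\nu$, and the exchange of two adjacent factors carries the sign $(-1)^{\beta_i\cdot\beta_{i+1}}$.
\end{theorem}

There are no strictly semistable sheaves for $\chi=1$. Hence the spaces $M(\beta,1)$ determine the motives of all the stacks $\cM^\sst(\nu)$.

\begin{corollary}\label{coprime}
Let $M$ and $M'$ be moduli spaces of class $\beta$ without strictly semistable sheaves, for any two Euler characteristics and polarizations. Then $\pi_*\Q_M\cong\pi_*\Q_{M'}$ in $\DM(B_\beta)$. In particular, their fibres over any curve, reduced or not, have isomorphic motives. If $M$ and $M'$ are smooth, they have isomorphic relative Chow motives in the sense of \cite{CH}.
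\end{corollary}

\begin{corollary}\label{hodge}
Let $\Bbbk=\mathbb C$. Up to a shift and twist depending only on $\beta$, the Hodge realization of $\BPS_{\beta,\chi}$ is isomorphic to $\pi_*\mathcal{BPS}_{M(\beta,\chi)}$ if $S^\circ$ is symplectic, and to $\pi_*\mathrm{IC}_{M(\beta,\chi)}$ if $S^\circ$ is del Pezzo. Here $\mathrm{IC}$ is the intersection complex of the closure of the stable locus.
\end{corollary}

Thus Theorem~\ref{main} lifts \cite[Thm.~1.2]{DHKSV} and the del Pezzo theorem to motives, with a single proof. In \S\ref{limits} we explain why \eqref{nef} cannot simply be dropped, and why Corollary~\ref{coprime} has no integral or multiplicative version in this generality.

\subsection{Main ideas}
We localize a class on the stack of all pure sheaves to the loci of direct sums $F_1\oplus\dots\oplus F_k$. The result is a series of rational functions in equivariant parameters $u_1,\dots,u_k$. BPS classes are defined by a decay condition on these series. The condition does not mention stability, and Hecke operators preserve it.

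To invert $\sT$ we use the Hecke operator $\sE$ attached to the whole surface. It raises dimension, so it is locally nilpotent. On localized classes it acts, up to a nilpotent term, as $-\sum t_i\,\partial/\partial u_i$, where $t_i$ is the normalized operator $\sT$ of the $i$-th summand. A rational function that decays cannot be killed by a power of this vector field unless all the $t_i$ agree. This replaces the trace argument of \cite[Prop.~4.4]{DHKSV}.

We take from \cite{DHKSV} the plan of working on the whole stack and of expressing $\otimes\,\cO(D)$ by Hecke operators; see also \cite{HMMS,MMSV}. Our localization is a form of Davison's localized coproduct \cite{Da}, and the proof of integrality follows the pattern of \cite{DM}. The decay condition is modelled on stable envelopes \cite{MO} and windows \cite{HLS}. For related descriptions of the BPS spaces of quivers, see \cite{DoM,JN}.

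\subsection{Conventions}
Motives and Chow groups have rational coefficients. We use \cite{CD} for $\DM$ and \cite{Kh} for its extension to stacks. Moduli stacks carry their derived structures, which matter only for Gysin maps. The slope of $(\beta,\chi)$ is $\chi/(\beta\cdot H)$.

\section{Localization to direct sums}

\subsection{Borel--Moore homology}
Fix a constructible motive $\cK$ over $B=B_\beta$. For a quotient stack $\cX$ of finite type whose classical truncation has a map $\rho$ to $B$, put
\[
A_d(\cX)=\Hom(\cK\{d\},\rho_*\omega_\cX),\qquad A(\cX)=\bigoplus_dA_d(\cX).
\]
If $\cK=f_*\Q_Y[j]$ with $f$ proper, this is the higher Chow group $\CH_d(\cX\times_BY,j)$. The twists of such objects generate the constructible motives as a thick subcategory. Hence
\begin{equation}\label{bounded}
A_d(\cX)=0\ \text{ for }d\gg0,\quad\text{and also for }d\ll0\text{ if $\cX$ is a scheme}.
\end{equation}
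If $\cX$ is only locally of finite type, $A_d(\cX)$ denotes the limit over its open substacks of finite type.

From \cite{Kh} we use the localization sequence, homotopy invariance for vector bundle stacks, pushforward $f_*$ along proper representable maps, and Gysin pullback $f^!$ along quasi-smooth maps. These satisfy functoriality, base change, and the projection and excess intersection formulas. All our constructions are natural in $\cK$.

\begin{remark}\label{param}
Let $Y$ be a scheme of finite type over $B_{\beta'}$ and let $\cK$ live over $B_{\beta+\beta'}$. Then $A(\cX\times Y)$ is the group $A(\cX)$ for the coefficient $\mathrm{pr}_!\mathrm{sum}^*\cK$, where $\mathrm{pr}$ and $\mathrm{sum}$ are the two maps out of $B_\beta\times Y$. So results proved for all $\cK$ hold with an extra factor $Y$ as a parameter. By approximating quotient stacks by schemes and taking limits, we may also take $Y$ to be a stack of sheaves.
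\end{remark}

\subsection{Stacks of one-dimensional sheaves}
Let $\cM(\nu)$ be the stack of all pure sheaves of class $\nu$ supported in $S^\circ$. The curve $D$ is not a component of any support, so $V=H^0(F|_D)$ is a vector bundle of rank $N$ on $\cM(\nu)$. The power sums of its Chern roots are
\[
P_j=j!\,\ch_j\,R\Gamma(F\otimes^L\cO_D).
\]
This formula also defines $P_j$ for zero-dimensional sheaves, and $P_j$ is additive in exact sequences.

For $\un=(\nu_1,\dots,\nu_k)$ with sum $\nu$, put $|\un|=k$ and $\cM(\un)=\prod\cM(\nu_i)$. For an open substack $\cX\subset\cM(\nu)$ of finite type, let $\cX(\un)\subset\cM(\un)$ be its preimage under direct sum. It is nonempty for only finitely many $\un$. Set $N_i=D\cdot\beta_i$ and $u_i=P_1(F_i)/N_i$.

The torus $\TT=\Gm^k$ rescales the summands, so $\mathrm B\TT$ acts on $\cZ=\cX(\un)$. By \eqref{bounded}, pullback along the action is a coaction $A(\cZ)\to A(\cZ)[z_1,\dots,z_k]$. It has the form $\exp(\sum z_i\partial_i)$, with commuting locally nilpotent operators $\partial_i$ satisfying $[\partial_i,u_j]=\delta_{ij}$. Therefore
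\[
A(\cZ)=A^\circ(\cZ)[u_1,\dots,u_k],
\]
where $A^\circ(\cZ)=\bigcap\ker\partial_i$ is the space of \emph{invariant} classes.

Let $\cR=\Q[u_i,(u_i-u_j)^{-1}]$, graded by degree, and fix a homogeneous basis $(\phi_\alpha)$ of it. Let $\widehat A(\cZ)$ be the space of series $\sum c_\alpha\phi_\alpha$ with $c_\alpha\in A^\circ(\cZ)$, having finitely many terms in each degree and none in large degrees. From now on, \emph{degree} means the top degree in the $u_i$, and we call the index $d$ of $A_d$ the \emph{dimension}.

A perfect complex $W$ of rank $r$ and weight $z_j-z_i\neq0$ has an invertible Euler class
\[
e(W)=(u_j-u_i)^r+\bar c_1(u_j-u_i)^{r-1}+\cdots,
\]
where the invariant classes $\bar c_n$ are the Chern classes attached to $\ch(W)\exp(u_i-u_j)$. For a vector bundle this is the top Chern class. We extend $e$ multiplicatively and write $e(F,G)=e(R\Hom(F,G))$. Let $A(\cZ)_{\rm loc}\subset\widehat A(\cZ)$ be obtained by inverting the Euler classes of such vector bundles.

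The degree is determined by the coaction. So it is independent of the choice of the classes $u_i$, and it is not increased by $\mathrm B\TT$-equivariant pushforwards or Gysin maps.

\subsection{The localization map}
In this subsection $\cX$ is more generally an open substack of finite type in a stack of tuples of sheaves, of filtered sheaves, or of Hecke modifications as in \S\ref{points}. Let $\cX^{(k)}$ be the stack of its objects with a decomposition into $k$ nonzero ordered summands. The definitions above apply to $\cX^{(k)}$. We write $f$ for a forgetful map between two such stacks, and $T_f^\mov$ for the part of nonzero weight of its tangent complex.

\begin{lemma}\label{loc}
There are maps $\lambda\colon A(\cX)\to A(\cX^{(k)})_{\rm loc}$ that commute with open restriction, Chern classes and the rescaling coactions on $A(\cX)$, and have the following properties.
\begin{enumerate}
\item If $f$ is proper and representable, then $\lambda f_*=f^{(k)}_*\lambda$.
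\item If $f$ is quasi-smooth, then $\lambda f^!=e(T_f^\mov)^{-1}(f^{(k)})^!\lambda$.
\item Decomposing in two stages gives the same result as decomposing at once. On a product, $\lambda$ may be computed one factor at a time.
\item Let $\cX\subset\cM(\nu)$ and suppose that $\lambda(a)=0$ for $k=2$. Then $a$ is killed by a power of any symmetric polynomial in the Chern roots of $V$ that vanishes when all the roots are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cX=[X/G]$, where $G$ is a product of general linear groups and $X$ is the quasi-projective derived scheme of frames in finitely many bundles of the form $H^0(F(m))$, $m\gg0$, or $V$. Let $W$ be the sum of these bundles. A partition of the frame into $k$ nonempty blocks defines a map $\TT\to G$, with centralizer $L$, and a splitting $W=\bigoplus W_i$ on $[X/L]$. As the block sizes vary, the stacks $[X^\TT/L]$ form an open and closed decomposition of $\cX^{(k)}$. Put
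\[
\epsilon=\prod_{i\neq j}e(W_i^\vee\otimes W_j).
\]

The stabilizer of a point of $X$ in the diagonal torus of $G$ is the unit group of an algebra of diagonal matrices. It is therefore defined by equalities between coordinates. If it does not contain $\TT$, two coordinates from different blocks are equal on it. Stratifying by stabilizers, we see as in \cite{EG} that $\epsilon$ acts nilpotently on $A([(X\smallsetminus X^\TT)/L])$, for every $\cK$. Hence the pushforward $\iota_*$ from the fixed locus is bijective after inverting $\epsilon$. Define
\[
\lambda(a)=e(\mathfrak g/\mathfrak l)\,\iota_*^{-1}(a_L),
\]
where $a_L$ is the pullback of $a$ to $[X/L]$. Parts (a) and (c) follow from functoriality of pushforward; in (a) we use frames pulled back from the target.

Part (b) is the argument of \cite{GP}. Choose frames on the source that include those of the target, so that $f$ lifts to an equivariant quasi-smooth map $\tilde f\colon X\to X'$. By base change we may assume that $\TT$ acts trivially on $X'$. Factor $\tilde f$ equivariantly into a closed immersion $X\to Y$, with normal bundle $\cN$, and a smooth map $Y\to X'$. Apply the refined Gysin map of $Y^\TT\to Y$ to $\tilde f^!a$. The excess intersection formula gives
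\[
e(T_{Y/X'}^\mov)\,\iota_*^{-1}\tilde f^!a=e(\cN^\mov)\,(\tilde f^\TT)^!a.
\]
Both Euler classes are non-zero-divisors, since their leading terms are nonzero polynomials in the $u_i$. As $T_{\tilde f}=T_f+\mathfrak g-\mathfrak g'$ in $K$-theory, (b) follows. The case $f=\mathrm{id}$ shows that $\lambda$ does not depend on the frames.

For (d), include $V$ among the framed bundles. The pullback of $a$ to the quotient by the diagonal torus is killed by a power of $\epsilon$ for every partition into two blocks. These polynomials vanish simultaneously only where all the Chern roots are equal. Since this pullback is injective, (d) follows from the Nullstellensatz.
\end{proof}

\subsection{The coproduct and the degree filtration}
For $\cX\subset\cM(\nu)$ and $a\in A(\cX)$, define
\[
\Delta_\un(a)=\prod_{i<j}e(F_i,F_j)^{-1}\cdot\lambda(a)|_{\cX(\un)}\in\widehat A(\cX(\un)).
\]
The complex $R\Hom(F_i,F_j)$ has rank $-\beta_i\cdot\beta_j$. So reordering $\un$ multiplies $\Delta_\un(a)$ by factors
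\begin{equation}\label{swap}
e(F_i,F_j)/e(F_j,F_i)=(-1)^{\beta_i\cdot\beta_j}+O\big((u_i-u_j)^{-1}\big).
\end{equation}

A \emph{refinement} $\um$ of $\un$ is obtained by decomposing each $\nu_i$ further, in any order. We define $\Delta_{\um/\un}$ on $A(\cX(\un))$ in the same way, using only pairs of summands of the same $F_i$. The torus of $\un$ is a subtorus of that of $\um$. For $\Phi\in\widehat A(\cX(\um))$, let $\deg_\un\Phi$ be the largest degree of a term of $\Phi$ along generic translates of the Lie algebra of this subtorus. The factors \eqref{swap} change neither $\deg$ nor $\deg_\un$.

\begin{lemma}\label{degrees}
Let $\um$ refine $\un$, and write $\Delta_\un(a)=\sum c_\alpha\phi_\alpha$. Then
\begin{align}
\deg_\un\Delta_\um(a)&\leqslant\deg\Delta_\un(a),\label{D1}\\
\deg\Delta_\um(a)&=\sup_\alpha\big(\deg\phi_\alpha+\deg\Delta_{\um/\un}(c_\alpha)\big).\label{D2}
\end{align}
\end{lemma}

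\begin{proof}
Order $\um$ compatibly with $\un$. As coordinates for $\um$, take the variables $u$ of $\un$, which are weighted averages of those of $\um$, and the differences $y$ inside each block. Expand the denominators that join two blocks in nonnegative powers of $y$. This embeds $\widehat A(\cX(\um))$ into the space of double series whose total degree and degree in $u$ are both bounded above. It preserves the total degree and turns $\deg_\un$ into the degree in $u$.

All our Euler classes are invertible on this space. Clearing denominators and applying Lemma~\ref{loc}(c) gives
\[
\Delta_\um(a)=\sum_\alpha\phi_\alpha(u)\,\Delta_{\um/\un}(c_\alpha).
\]
Since $c_\alpha$ is invariant, the series $\Delta_{\um/\un}(c_\alpha)$ involves only $y$. Both claims follow.
\end{proof}

\begin{definition}
Let $F_p\subset A(\cX)$ consist of the classes $a$ such that
\[
2\deg\Delta_\un(a)+|\un|\leqslant p\quad\text{for all }\un,\text{ including }\un=(\nu).
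\]
The space of \emph{BPS classes} is $\fb(\cX)=F_1$. More generally, $\fb(\cX(\un))$ consists of the classes $c$ with $2\deg\Delta_{\um/\un}(c)\leqslant|\un|-|\um|$ for all refinements $\um$, including $\un$ itself. On a stack of infinite type we impose these conditions on each open substack of finite type.
\end{definition}

BPS classes are invariant. On a product of stacks, a class is BPS if and only if it is so in each factor, with the other factors as parameters. Indeed, $\Delta_{\um/\un}$ is then a composite of commuting operators in separate groups of variables.

For $\cX$ of finite type, every class lies in some $F_p$, and $F_0=0$. The \emph{symbol} of $a\in F_p$ at $\un$ is the term of degree $(p-|\un|)/2$ in $\Delta_\un(a)$. By \eqref{swap}, the symbols are equivariant for the signed action of permutations in Theorem~\ref{integrality}.

\begin{lemma}\label{symbol}
Every symbol is a polynomial in the $u_i$ with coefficients in $\fb(\cX(\un))$.
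\end{lemma}

\begin{proof}
The statement on coefficients follows from \eqref{D2}. A homogeneous term of degree $n$ with a pole of order $m>0$ on $u_i=u_j$ has degree $n+m$ along that hyperplane. If the symbol had such a pole, merging $\nu_i$ and $\nu_j$ would give, by \eqref{D1}, a tuple $\un'$ with $2\deg\Delta_{\un'}(a)+|\un'|\geqslant p+1$. This contradicts $a\in F_p$.
\end{proof}

\section{BPS classes and integrality}

\subsection{Restriction to the semistable locus}
The next proposition is the only place where \eqref{nef} is used directly.

\begin{proposition}\label{restriction}\hfill
\begin{enumerate}
\item Restriction to $\cM^\sst(\nu)$ is injective on the classes $a\in A(\cM(\nu))$ such that $\deg\Delta_\un(a)<0$ whenever $|\un|=2$.
\item Restriction is an isomorphism $\fb(\cM(\nu))\cong\fb(\cM^\sst(\nu))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Order sheaves lexicographically by the slope and then the $H$-degree of their maximal destabilizing subsheaf. This exhausts $\cM(\nu)$ by an increasing sequence of open substacks of finite type, starting with $\cM^\sst(\nu)$. It suffices to compare two consecutive ones, $\cU'\subset\cU$.

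The closed complement $\cS=\cU\smallsetminus\cU'$ classifies extensions $0\to F'\to F\to F''\to0$, with $F'$ the maximal destabilizing subsheaf. It has a map $\gr$ to $\cZ=\bigsqcup\cU(\nu'',\nu')$, where $\nu'$ runs over the finitely many classes of the given slope and degree.

We have $\Hom(F',F''\otimes K_S)=0$. Indeed, the image $I$ of a nonzero map has slope at least that of $F'$. By \eqref{nef} so does $I\otimes K_S^{-1}\subset F''$, which is impossible. Thus $\mathrm{Ext}^2(F'',F')=0$, and $\gr$ is a vector bundle stack with tangent complex $R\Hom(F'',F')[1]$. Let $i\colon\cS\to\cU$ be the inclusion. Lemma~\ref{loc}(a),(b) gives
\begin{equation}\label{retract}
\Delta(i_*\gr^!y)=y\qquad(y\in A(\cZ)),
\end{equation}
where $\Delta$ collects the maps $\Delta_{(\nu'',\nu')}$. So $i_*$ is injective for all shifts of $\cK$, and we obtain an exact sequence
\[
0\to A(\cZ)\to A(\cU)\to A(\cU')\to0.
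\]
A nonzero $y$ is a polynomial and has degree at least $0$. This proves (a) and the injectivity in (b).

Now lift a class of $\fb(\cU')$ to an invariant class $a\in A(\cU)$. Then $\Delta(a)$ is a series in $u_1-u_2$. Subtracting $i_*\gr^!$ of its polynomial part, we may assume that $\deg\Delta(a)<0$. We claim that $a\in F_1$.

Otherwise, let $p\geqslant2$ be minimal with $a\in F_p$. Choose $\um$ with a nonzero symbol, and let $c$ be a nonzero coefficient of that symbol. The class $c$ vanishes on $\cU'(\um)$, so it comes from the preimage of $\cS$. The maximal destabilizing subsheaf of $\bigoplus F_j$ has the form $\bigoplus F'_j$. Hence this preimage is a disjoint union of vector bundle stacks over the stacks $\cU(\um')$, where the refinement $\um'$ lists the nonzero classes among the $F_j/F'_j$ and $F'_j$.

Write $c=\sum i_*\gr^!y_{\um'}$ accordingly, and choose a nonzero $y_{\um'}$. As in \eqref{retract}, we have $\Delta_{\um'/\um}(c)=y_{\um'}$. Then \eqref{D2} gives
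\[
2\deg\Delta_{\um'}(a)\geqslant p-|\um|.
\]
Since $a\in F_p$, this forces $\um'=\um$. So $\um$ refines some $(\nu'',\nu')$. By \eqref{D1}, the symbol at $\um$ has negative degree along the torus of $(\nu'',\nu')$. But it is a nonzero polynomial by Lemma~\ref{symbol}, a contradiction.
\end{proof}

If all semistable sheaves of class $\nu$ are stable, they are indecomposable and $\cM^\sst(\nu)\to M(\nu)$ is a $\Gm$-gerbe. In this case pullback gives
\begin{equation}\label{generic}
\fb_d(\cM^\sst(\nu))=A^\circ_d(\cM^\sst(\nu))\cong A_{d+1}(M(\nu)).
\end{equation}

\subsection{The PBW theorem}
In this subsection all classes have the same slope. Let $m_\un=\ev_*\gr^!$ be the Hall product \cite{KV}, defined by filtrations whose first graded piece $F_1$ is a quotient and whose last piece $F_k$ is a subsheaf. The map $\ev$ is proper. The map $\gr$ is quasi-smooth, with tangent complex of class $-\sum_{i<j}R\Hom(F_i,F_j)$.

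\begin{proposition}\label{PBW}
The Hall products define an isomorphism
\[
\bigoplus_{k\geqslant1}\Big(\bigoplus_{|\un|=k}\fb(\cM^\sst(\un))[u_1,\dots,u_k]\Big)^{\mathfrak S_k}\cong A(\cM^\sst(\nu)).
\]
In particular, the functor $\cK\mapsto\fb(\cM^\sst(\nu))$ takes exact triangles to long exact sequences.
\end{proposition}

\begin{proof}
A decomposition of type $\um$ of a filtered sheaf of type $\un$ determines a matrix $\mathbf n=(\nu_{ij})$ with row sums $\nu_i$ and column sums $\mu_j$. Its nonzero entries refine both tuples. Lemma~\ref{loc}(a),(b) gives
\[
\Delta_\um m_\un(c)=\sum_{\mathbf n}m_{\mathbf n/\um}
\Big(\prod_{i<i',\,j>j'}\frac{e(F_{ij},F_{i'j'})}{e(F_{i'j'},F_{ij})}\cdot\Delta_{\mathbf n/\un}(c)\Big).
\]
Here $m_{\mathbf n/\um}$ multiplies within each column, and fractions are expanded for the torus of $\um$. Every denominator joins two different columns, so this expansion does not increase degrees.

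Let $c$ be homogeneous of degree $n$ with BPS coefficients, and put $p=2n+|\un|$. The term indexed by $\mathbf n$ has degree at most $(p-|\mathbf n|)/2$, and $|\mathbf n|\geqslant\max(|\un|,|\um|)$. Hence $m_\un(c)\in F_p$, and its symbols vanish for $|\um|<|\un|$. For $|\um|=|\un|$ only permutation matrices contribute. By \eqref{swap}, these symbols form the signed symmetrization of $c$.

Given a nonzero element of the source, consider the largest $p$ that occurs, and then the smallest $k$. The corresponding symbol of its image is nonzero, which proves injectivity.

Conversely, let $a\in F_p$ and let $k$ be the smallest length at which it has a nonzero symbol. By Lemma~\ref{symbol}, the symbols of length $k$ form an element $c$ of the source. Subtracting the image of $c/k!$ from $a$ increases $k$. Since $k\leqslant\beta\cdot H$, we reach $F_{p-1}$ after finitely many steps. Surjectivity follows by induction on $p$.

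The last claim holds because the term $k=1$ is a natural direct summand of $A(\cM^\sst(\nu))$.
\end{proof}

\section{Hecke operators}

\subsection{The action of zero-dimensional sheaves}\label{points}
Put $\bA=\bigoplus_\chi A(\cM(\beta,\chi))$. Let $\cZ_n$ be the stack of sheaves of length $n$ on $S$. Consider the stack of extensions
\[
0\to F'\to F\to Q\to0
\]
with $F$ pure and $Q\in\cZ_n$. The map $\gr$ recording $(Q,F')$ is quasi-smooth of relative dimension $0$, and the map $\ev$ recording $F$ is proper. A class $z\in\CH_d(\cZ_n)$ defines the operator $T_z(a)=\ev_*\gr^!(z\times a)$ on $\bA$. It raises $\chi$ by $n$ and the dimension by $d$.

Let $*$ be the Hall product of zero-dimensional sheaves. Base change and the projection formula give, as in \cite{MMSV},
\begin{equation}\label{action}
T_zT_{z'}=T_{z*z'},\qquad [P_j,T_z]=T_{P_j\cap z}.
\end{equation}

The truncation of $\cZ_1$ is $S\times\mathrm B\Gm$. For $\gamma\in\CH^*(S)$, let $T_\gamma$ be the operator attached to $\gamma\cap[S\times\mathrm B\Gm]$. It is computed on the \emph{Hecke stack}, obtained by base change to this truncation. Set
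\[
\sE=T_1,\qquad\sT=T_D.
\]
Then $\sE$ raises the dimension by one, and $\sT$ preserves it. Let $\sigma$ be the pushforward along $F\mapsto F(D)$. It commutes with $\sE$ and $\sT$. Finally, put
\[
\Theta=\sigma-(\sT/N)^N.
\]

\subsection{Twisting as an iterated commutator}
Let $\delta$ be the derivation $[-,\sE]$ of $\mathrm{End}(\bA)$.

\begin{proposition}\label{commutator}\hfill
\begin{enumerate}
\item We have $\delta P_1=\sT$ and $\delta\sT=0$.
\item There is a symmetric polynomial $f$ in the Chern roots of $V$, vanishing when all the roots are equal, such that $\delta^Nf=N!\,\Theta$ and $\delta^{N+1}f=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a dimension argument of the kind familiar from Nakajima's operators.

\emph{Step 1.} Let $\cN_n\subset\cZ_n$ be the locus of sheaves supported at a single point of $D$. It is irreducible of dimension $0$, because the variety of commuting pairs of nilpotent $n\times n$ matrices is irreducible of dimension $n^2-1$ in every characteristic \cite{Pr}.

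Suppose that $z$ is supported on $\cN_n$. The two products of $z$ with $[S\times\mathrm B\Gm]$ lift to the stack of triples $(Q,x,y)$ such that $x\in D$ and $Q$ has support cycle $nx+y$. They agree where $x\neq y$, since the extensions split uniquely there. So their difference is supported on $\cN_{n+1}$.

On $\cZ_1$ we have $P_j=h^j-(h-D)^j$, where $h$ generates $\CH^1(\mathrm B\Gm)$. By \eqref{action}, $\delta P_1=\sT$. Moreover, for $n\geqslant1$, the operator $\delta^nP_j$ is attached to a class of dimension $n-j$ on $\cN_n$. Therefore
\begin{equation}\label{pj}
\delta^{j+1}P_j=0,\qquad \mathsf p_j:=\delta^jP_j/j!=c_jT_{[\cN_j]},
\end{equation}
with constants $c_j\in\Q$ independent of $\beta$, $S^\circ$ and $\cK$. This proves (a).

\emph{Step 2.} Let $\mathcal T\subset\cZ_N$ be the smooth stack, of dimension $0$, of sheaves of length $N$ on the curve $D$. By adjunction, an extension of $Q\in\mathcal T$ by $F'$ is a map $Q\to F'(D)|_D$. The middle term is pure exactly when this map is injective. So $T_{[\mathcal T]}$ is given by the derived scheme of subsheaves of length $N$ of $F'(D)|_D$. In class $\beta$ this sheaf has length $N$, whence $T_{[\mathcal T]}=\sigma$. This observation is \cite[Prop.~4.8]{DHKSV}.

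\emph{Step 3.} Steps 1 and 2 do not use \eqref{nef}, so we may test them on any smooth connected curve $C\subset S$ meeting $D$ transversally in points $x_1,\dots,x_n$. Take for $\cK$ the skyscraper at $C$. Then $\bA$ is the Chow group of the Picard stack of $C$, and $\sE$ is induced by $(L,x)\mapsto L(x)$.

Let $h_a=c_1(L|_{x_a})$ and let $\tau_a$ be translation by $x_a$. Then $P_j=\sum h_a^j$ and $\delta h_a=\tau_a$, while $\tau_a$ commutes with $\sE$ and $h_a$. Thus $\mathsf p_j=\sum\tau_a^j$. On the fundamental classes of the components, $\mathsf p_j$ acts with coefficient $n$, and $T_{[\mathcal T]}$ acts with coefficient $\binom nN$ by Step 2. In particular $c_j\neq0$.

\emph{Step 4.} Stratify the locus of sheaves of length $N$ set-theoretically supported on $D$ by the partition of $N$ given by the support cycle. Each stratum is irreducible of dimension $0$. The product $[\cN_{n_1}]*\dots*[\cN_{n_r}]$ is a positive multiple of the closure of the stratum $(n_1,\dots,n_r)$, plus closures of strata with fewer parts. By triangularity, $[\mathcal T]$ is a linear combination of such products.

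Hence $T_{[\mathcal T]}=\Psi(\mathsf p_1,\dots,\mathsf p_N)$ for a universal polynomial $\Psi$ of weight $N$. By Step 3 we have $\Psi(n,\dots,n)=\binom nN$ for infinitely many $n$, and so $\Psi(N,\dots,N)=1$. Therefore
\[
f=\Psi(P_1,\dots,P_N)-(P_1/N)^N
\]
vanishes when all the roots are equal. The Leibniz rule and \eqref{pj} now give (b).
\end{proof}

\subsection{Hecke operators and the coproduct}
Let $\bA^{\leqslant k}\subset\bA$ be the subspace killed by all $\Delta_\un$ with $|\un|>k$. Put $\fb_\beta=\bigoplus_\chi\fb(\cM(\beta,\chi))$. An index $i$ on an operator means that it acts on the $i$-th factor of $\cM(\un)$.

\begin{proposition}\label{heckecop}\hfill
\begin{enumerate}
\item The operators $\sE$, $\sT$ and $\sigma^{\pm1}$ preserve $\fb_\beta$ and each $\bA^{\leqslant k}$.
\item The scheme $B$ is covered by open subsets over which the following holds. The maps $\Delta_\un$ intertwine $\sE$, $\sT$ and $\sigma$ with $\sum\sE_i$, $\sum\sT_i$ and $\prod\sigma_i$, and the operators $\sT_i$ and $\sigma_i$ commute with all the $u_j$.
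\end{enumerate}
\end{proposition}

\begin{proof}
A graded quotient $Q$ of length one of $\bigoplus F_j$ is a quotient of a single $F_i$. There, the moving part of the tangent complex of $\gr$ is $\bigoplus_{j\neq i}R\Hom(Q,F_j)[1]$. By Lemma~\ref{loc}(a),(b), the coproduct turns $T_\gamma$ into the sum over $i$ of the Hecke correspondences of the $i$-th factor with the insertions $\gamma\zeta_i$, where
\[
\zeta_i=\prod_{j<i}\frac{e(Q,F_j)}{e(F_j,Q)}=\prod_{j<i}\frac{e(Q,F_j)}{e(Q,F_j\otimes K_S)}.
\]
The second equality is Serre duality, the complexes having rank zero. Since $\zeta_i$ has degree $0$, this proves (a) for $\sE$ and $\sT$. The operator $\sigma$ is intertwined with $\prod\sigma_i$ by transport of structure.

For (b), write $K_S=\Gamma_1-\Gamma_2$, with smooth connected curves $\Gamma_1,\Gamma_2$ of degree greater than $\beta\cdot H$. Let $\mathcal C\to B$ be the universal curve. For $\Gamma\in\{D,\Gamma_1,\Gamma_2\}$, the intersection $\Xi_\Gamma=\mathcal C\cap(B\times\Gamma)$ is finite over $B$. A line bundle on a finite $B$-scheme is trivial locally on $B$. So we may assume that $\cO(D)$ is trivial on $\Xi_D$, and that the line bundle of the diagonal of $\Gamma\times\Gamma$ is trivial on $\Xi_\Gamma\times_B\Xi_\Gamma$.

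The first assumption gives $H^0(F_i(D)|_D)\cong H^0(F_i|_D)$, so $\sigma_i$ commutes with $u_i$. It also gives $D^2=0$ on $\mathcal C$. The support $x$ of $Q$ lies on $\mathcal C$, so $[P_1,\sT]=T_{D^2}$ vanishes on each factor.

For $x\in\Xi_\Gamma$, the derived fibre $F_j|_x$ is the cone of a map
\[
H^0(F_j|_\Gamma(-x))\to H^0(F_j|_\Gamma).
\]
These two vector bundles are isomorphic by the second assumption. By the projection formula, $[\Gamma]\cdot\ch(F_j|_x)=0$ as $x$ runs over $\mathcal C$. Hence $K_S\cdot\ch(F_j|_x)=0$ on the Hecke stack. The numerator and denominator of $\zeta_i$ then come from complexes with the same Chern character, so $\zeta_i=1$.
\end{proof}

\section{Proof of $\chi$-independence}

\subsection{Two algebraic lemmas}

\begin{lemma}\label{nilpotent}
Let $\sE$ and $f$ be locally nilpotent operators on a $\Q$-vector space, and let $\delta=[-,\sE]$. If $\delta^{N+1}f=0$, then $\delta^Nf$ is locally nilpotent.
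\end{lemma}

\begin{proof}
For any vector $a$, the expression $\exp(s\sE)a$ is a polynomial in $s$, so it is killed by some $f^n$. Hence
\[
\Big(\sum_{j\leqslant N}s^j\delta^jf/j!\Big)^na=\exp(-s\sE)f^n\exp(s\sE)a=0.
\]
Take the coefficient of $s^{Nn}$.
\end{proof}

\begin{lemma}\label{liouville}
Let $\Lambda$ be a $\Q[t_1,\dots,t_k]$-module and let $\Phi\in\Lambda\otimes\cR$ be killed by a power of $\xi=\sum t_i\,\partial/\partial u_i$. Suppose that, for each partition of $\{1,\dots,k\}$ into two nonempty blocks, $\Phi$ has negative degree along the vectors that are constant on each block. Then $\Phi$ is killed by a power of each $t_i-t_j$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is generated by the finitely many coefficients of $\Phi$. Let $\mathfrak m$ be a maximal ideal in its support. A surjection $\Lambda\to\Q[t]/\mathfrak m$ takes $\Phi$ to a nonzero rational function $\bar\Phi$ satisfying the same hypotheses, with the $t_i$ now scalars.

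If $t_i\neq t_j$, then $\xi$ strictly increases the order of any pole along $u_i=u_j$. So $\bar\Phi$ has no such pole. Suppose that $I=\{i:t_i=t_1\}$ is a proper subset. Then the denominator of $\bar\Phi$ is constant along the vectors that are constant on $I$ and on its complement. The degree of $\bar\Phi$ along these vectors is therefore nonnegative, a contradiction. Thus $\Lambda$ is supported on $t_1=\dots=t_k$.
\end{proof}

\subsection{Invertibility of the Hecke operator}

\begin{theorem}\label{unipotent}
The operator $\Theta$ is nilpotent on $\fb_\beta$, with an exponent independent of $\cK$. Consequently $\sT$ is bijective on $\fb_\beta$.
\end{theorem}

We first note a consequence, which is also used in the induction. Suppose that the theorem holds for $\beta_1,\dots,\beta_k$. Apply it one factor at a time, together with Proposition~\ref{restriction}, \eqref{generic} and Remark~\ref{param}. For all $\chi_1,\dots,\chi_k$ we obtain
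\begin{equation}\label{multi}
\fb_d(\cM(\un))\cong\fb_d\Big(\prod\cM^\sst(\nu_i)\Big)\cong A_{d+k}\Big(\prod M(\beta_i,1)\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{unipotent}]
We argue by induction on $\beta\cdot H$, with $D$ fixed.

\emph{Reductions.} It suffices to prove that $\Theta$ is locally nilpotent. Indeed, $\sigma^{-1}(\sT/N)^N$ is then invertible, and so is $\sT$. By \eqref{generic}, every class with $\chi=1$ is a pullback of the universal class for $\cK=\pi_*\omega_{M(\beta,1)}$. A power of $\Theta$ that kills the universal class kills $\fb_\beta$ for every $\cK$, because $\Theta$ commutes with $\sT$.

By Propositions~\ref{restriction} and~\ref{PBW}, the functor $\cK\mapsto\fb_\beta$ takes triangles to exact sequences. Local nilpotence is stable under extensions. By Mayer--Vietoris, we may therefore assume that $\cK$ is extended by zero from one of the open subsets in Proposition~\ref{heckecop}(b).

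By Proposition~\ref{restriction}(a), both $\fb_\beta$ and $\bA^{\leqslant1}$ embed in $\bigoplus_\chi A(\cM^\sst(\beta,\chi))$. Up to tensoring with powers of $\cO(H)$, there are only finitely many of these stacks. So \eqref{bounded} bounds the dimensions from above, uniformly in $\chi$. Hence $\sE$ is locally nilpotent on $\fb_\beta$ and on $\bA^{\leqslant1}$.

\emph{Classes with zero coproduct.} The space $\bA^{\leqslant1}$ is stable under $\sE$ and under the polynomial $f$ of Proposition~\ref{commutator}. By Lemma~\ref{loc}(d) for the semistable locus and the embedding above, $f$ is locally nilpotent on it. By Lemma~\ref{nilpotent}, so is $\Theta$.

\emph{The remaining classes.} We have $\bA=\bA^{\leqslant k}$ for $k\geqslant\beta\cdot H$. It thus remains to show the following: if $k\geqslant2$ and $a\in\fb_\beta\cap\bA^{\leqslant k}$, then $\Theta^na\in\bA^{\leqslant k-1}$ for large $n$. We may assume that $a$ has a fixed Euler characteristic and a fixed dimension $d$. Fix one of the finitely many decompositions $\beta=\beta_1+\dots+\beta_k$, and put
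\[
\Lambda=\bigoplus_\chi\ \prod_{\chi_1+\dots+\chi_k=\chi}\fb(\cM(\un)).
\]
By the induction hypothesis, \eqref{multi} and \eqref{bounded}, only finitely many dimensions occur in $\Lambda$. Let $\Phi$ be the family of the series $\Delta_\un(a)=\sum c_\alpha\phi_\alpha$ as the $\chi_i$ vary.

We claim that $\Phi\in\Lambda\otimes\cR$. By \eqref{D2}, all further coproducts of $c_\alpha$ vanish, so $c_\alpha$ is a BPS class. Its dimension is
\[
d+\deg\phi_\alpha-\textstyle\sum_{i<j}\beta_i\cdot\beta_j.
\]
So only finitely many degrees occur in $\Phi$. If a term of degree $n$ has a pole of order $m$ along $u_i=u_j$, then $n+m\leqslant0$ by \eqref{D1}, since $a$ is a BPS class. So the pole orders are bounded as well, independently of the $\chi_i$. These bounds define a finite-dimensional subspace of $\cR$, which proves the claim.

Put $t_i=\sT_i/N_i$. By Proposition~\ref{commutator}(a), we have $[u_i,\sE_i]=t_i$ and $[t_i,\sE_i]=0$. By Proposition~\ref{heckecop}(b), the coproduct therefore intertwines $\sE$ with the operator
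\[
\Big(\sum\sE_i\Big)\otimes1-\xi\quad\text{on }\Lambda\otimes\cR.
\]
The two terms commute, and the first is nilpotent because it raises dimension. A power of $\sE$ kills $a$, so a power of $\xi$ kills $\Phi$. The degree hypothesis of Lemma~\ref{liouville} holds by \eqref{D1}, again because $a$ is a BPS class. Hence each $t_i-t_j$ acts nilpotently on $\Phi$.

By induction, each $\sigma_i-t_i^{N_i}$ is nilpotent on $\Lambda$. Finally, the coproduct intertwines $\Theta$ with
\[
\prod_i\sigma_i-\Big(\sum_iN_it_i/N\Big)^N.
\]
In the commutative algebra generated by the $t_i$ and $\sigma_i$, this element lies in the ideal generated by the $t_i-t_j$ and the $\sigma_i-t_i^{N_i}$. So a power of it kills $\Phi$, as required.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{integrality}]
By \eqref{multi} with $k=1$, the functor $\cK\mapsto\fb_0(\cM^\sst(\beta,\chi))$ is represented by a constructible motive. We define $\BPS_{\beta,\chi}$ to be this motive. Parts (a), (b) and (c) of Theorem~\ref{main} are then \eqref{generic}, Proposition~\ref{restriction}(b) and Theorem~\ref{unipotent}, by the Yoneda lemma.

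By \eqref{multi} and the K\"unneth formula, $\fb_0(\cM^\sst(\un))$ is represented by $\BPS_{\nu_1}\boxtimes_\oplus\dots\boxtimes_\oplus\BPS_{\nu_k}$. The Hall product raises dimension by $\sum_{i<j}\beta_i\cdot\beta_j$, and each $u_i$ lowers it by one. So the Yoneda lemma gives the morphism in Theorem~\ref{integrality}. By Proposition~\ref{PBW}, it induces a bijection on maps from every constructible motive. These motives are compact generators of $\DM(B_\beta)$, so it is an isomorphism. The term $k=1$ exhibits $\BPS_\nu$ as a direct summand.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coprime}]
Theorem~\ref{main} gives $\pi_*\omega_M\cong\pi_*\omega_{M'}$. Since $\pi$ is proper, Verdier duality gives the first claim and base change gives the second. For smooth $M$ and $M'$, the morphisms $\pi_*\Q_M\to\pi_*\Q_{M'}$ are the relative correspondences of degree zero on $M\times_BM'$.
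\end{proof}

\begin{proof}[Proof of Corollary~\ref{hodge}]
Our proofs use only \eqref{bounded}, the formal properties listed after it, and relations between algebraic cycles. So they also apply to mixed Hodge modules, with the formalism of \cite{Tu}. The decomposition in Theorem~\ref{integrality} thus holds for Hodge modules, with $\pi_*\omega_{M(\beta_i,1)}\{-1\}$ in place of $\BPS_{\nu_i}$.

In the completed Grothendieck group, the same identity holds with the normalized pushforwards of the BPS sheaves in the symplectic case \cite{DHS}, \cite[(1.1)]{DHKSV}. It holds with those of the intersection complexes in the del Pezzo case \cite{Me}. By induction on $\beta\cdot H$, the terms with $k=1$ have the same class. In both cases $M(\beta,1)$ is smooth, and the two complexes being compared are pure of the same weight. They are therefore isomorphic.
\end{proof}

\subsection{Limits of the statement}\label{limits}
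Corollary~\ref{coprime} fails without \eqref{nef}. Let $S^\circ$ be the total space of a line bundle of negative degree on a complex curve $C$ of genus at least $2$. The semistable sheaves of class $5[C]$ are the semistable bundles of rank $5$ on $C$. Their moduli spaces in degrees $1$ and $2$ have different Betti numbers \cite{HN}. For such surfaces one has to use semistable sheaves on the threefold $K_S$ instead. We prove no motivic statement in that setting, nor for general Calabi--Yau threefolds.

Rational coefficients are also needed. Take an elliptic K3 surface with integral fibres and no section, and let $\beta$ be the fibre class. The generic fibre of $M(\beta,0)$ has a zero-cycle of degree one, while that of $M(\beta,1)$ does not.

Finally, the isomorphisms cannot in general respect cup products, since the cohomology rings for $S=\mathbb P^2$ depend on $\chi$ \cite{LMP}. We do not know whether, for symplectic surfaces, they can be made multiplicative relative to $B_\beta$.

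\end{document}
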